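\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\U}{{\mathbb U}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\trg}{{\rm trg}}
\newcommand{\res}{{\rm res}}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}
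\title{Fourfold Massey products and pro-$p$ absolute Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ we show that the Massey Vanishing Conjecture fails for a field whose absolute Galois group is a pro-$p$-group. The field can be chosen to contain $\C$. We start from the fourfold product which Min\'a\v{c}, T\^an and Th\d{o} recently showed to be defined and non-vanishing. We prove that, over any extension of degree prime to $p$, there is a linear form on $H^2$ which is equal to $1$ on the whole product. Thus $0$ is not even an affine combination of values of the product. The same form shows that the product does not vanish with coefficients in any non-zero $\F_p$-algebra, commutative or not. It comes from a reciprocity law in codimension two on an alteration of a product of Severi--Brauer varieties.
\end{abstract}
\maketitle

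\section{Introduction}
One would like to know which profinite groups are absolute Galois groups of fields. A Sylow subgroup of an absolute Galois group is again an absolute Galois group, so pro-$p$-groups form the first case of this problem. Massey products have been one of the few sources of restrictions which hold for all fields.

M.~J.~Hopkins and K.~G.~Wickelgren \cite{HW} proved that a triple Massey product of characters modulo $2$ over a global field contains $0$ as soon as it is defined. In \cite{MT1}, J.~Min\'a\v{c} and N.~D.~T\^an proved this for all fields, and they used it to exclude many relations from pro-$2$ Galois groups. They conjectured the same vanishing for all primes $p$ and all lengths $n\geq 3$ (\cite[Conjecture 1.6]{MT1}). This became known as the Massey Vanishing Conjecture. It holds for $n=3$ by work of E.~Matzri, I.~Efrat, Min\'a\v{c} and T\^an (\cite{Ma,EM,MT2}), for number fields by a theorem of Y.~Harpaz and O.~Wittenberg \cite{HaW}, and for $n=4$, $p=2$ by a theorem of A.~Merkurjev and F.~Scavia \cite{MS1}.

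Two very recent results point in opposite directions. P.~Pstr\k{a}gowski \cite{Ps} proved the Elementary Type Conjecture. Together with work of C.~Quadrelli \cite{Qu}, this shows that every \emph{finitely generated} pro-$p$ absolute Galois group has the vanishing property in all lengths. On the other hand, Min\'a\v{c}, T\^an and N.~X.~Th\d{o} disproved the conjecture for general fields.

\begin{thm}[{\cite[Theorem 1.1]{MTT}}]
\label{thm:MTT}
Let $p$ be odd and let $\kappa$ be a field containing a primitive $p$-th root of unity. There are a finitely generated extension $F/\kappa$ and $a,b,c\in H^1(F,\F_p)$ such that $\langle a,b,c,a\rangle$ is defined and does not contain $0$.
\end{thm}

The absolute Galois group of this field is far from being pro-$p$, and Theorem~\ref{thm:MTT} does not decide what happens on a Sylow subgroup. A single cohomology class cannot die in an extension of degree prime to $p$. A Massey product, however, acquires new defining systems there, and they cannot be corestricted. In geometric terms, vanishing is the existence of a rational point on a homogeneous space with finite stabilizers (see \cite{HaW}), and such a space can have a zero-cycle of degree one and no rational point (\cite{Fl}). The proof in \cite{MTT} uses unique factorization and resultants in a polynomial ring, which are not available over a finite extension of $F$. So it remained possible that the conjecture was a correct restriction on pro-$p$ absolute Galois groups. We show that it is not.

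\begin{thm}
\label{thm:main}
Let $p$ be odd and let $\kappa$ be a field containing a primitive $p$-th root of unity. There are a field $\Omega\supset\kappa$ whose absolute Galois group is a pro-$p$-group, and $a,b,c\in H^1(\Omega,\F_p)$, such that $\langle a,b,c,a\rangle$ is defined and does not contain $0$.
\end{thm}

This follows from a more precise result. By an $\F_p$-algebra we mean an associative algebra with unit, not necessarily commutative. For such an algebra $R$, we denote by $\langle a,b,c,a\rangle_R$ the Massey product formed with $R$-valued cochains. It is a subset of $H^2(-,\F_p)\otimes R$.

\begin{thm}
\label{thm:linear}
Let $p$ be odd and let $L$ be a field containing a primitive $p$-th root of unity. Let $a,b,c\in H^1(L,\F_p)$ be such that $a\cup b$ and $a\cup c$ are linearly independent. Let $F$ be the function field of the product of Severi--Brauer varieties attached to these two classes in Section~\ref{sec:SB}. Let $\Omega/F$ be a separable algebraic extension all of whose finite subextensions have degree prime to $p$. Then there is a linear form
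\[
\lambda\colon H^2(\Omega,\F_p)\to \F_p
\]
such that, for every $\F_p$-algebra $R$ and every element $\alpha$ of the product $\langle a,b,c,a\rangle_R$ over $\Omega$,
\[
(\lambda\otimes\id_R)(\alpha)=1 .
\]
\end{thm}

Theorem~\ref{thm:linear} rules out three natural weakenings of the conjecture, and any combination of them. One cannot obtain $0$ by an extension of the field of degree prime to $p$, by passing to the affine span of the product, or by enlarging the coefficients to $\overline{\F}_p$ or to a matrix algebra.

The form $\lambda$ can be read as a relation. Let $1\to N\to S\to G\to 1$ be a minimal presentation of a pro-$p$-group. Then the transgression $\trg\colon H^1(N,\F_p)^G\to H^2(G,\F_p)$ is bijective, and each $r\in N$ has a trace map $\tr_r(\alpha)=\trg^{-1}(\alpha)(r)$. The method of \cite[Section 7]{MT1} excludes a group by finding a relation whose trace map is a non-zero constant on a triple Massey product. In length four, such relations do occur in Galois theory.

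\begin{cor}
\label{cor:relation}
For every odd $p$ there is a pro-$p$ absolute Galois group $G$ with a defined product $\langle a,b,c,a\rangle$ and the following property. In any minimal presentation of $G$ there is a relation $r$ such that $\tr_r(\alpha)=1$ for all $\alpha\in\langle a,b,c,a\rangle$.
\end{cor}

\begin{rmks}
1) By \cite{Ps} and \cite{Qu}, the product in Theorem~\ref{thm:main} vanishes on every finitely generated closed subgroup of $G_\Omega$.

2) Let $W$ be an $F$-variety which has a point over a finite extension exactly when the product in Theorem~\ref{thm:linear} vanishes there. Then all closed points of $W$ have degree divisible by $p$. The product does vanish over the cyclic extension cut out by $b$, where a block diagonal representation can be used. Hence $W$ has index exactly $p$.

3) Theorem~\ref{thm:linear} also applies to the arithmetic examples of \cite[Theorem 1.3]{MTT}, such as $\langle 91,2,3,91\rangle$ for $p=3$ and $L=\Q(\mu_3)$.
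\end{rmks}

Let us say what is taken from earlier work. The field $F$, the proof that the product is defined (Proposition~\ref{prop:defined}) and the norm computation in Lemma~\ref{lem:norm} are due to \cite{MTT}. So is the idea of separating the common components of two divisors and counting an intersection modulo $p^3$. That paper in turn builds on a parity argument of Merkurjev and Scavia on conics \cite{MS2}. The new ingredient is the reciprocity law of Proposition~\ref{prop:reciprocity}. It holds on any regular projective variety, it is linear in the cohomology class, and it does not assume that this class is zero. These features give the three improvements above.

Our results are limited to length four and odd $p$. They sharpen a known counterexample, and they fall short of the larger goal of a positive description of the relations of all pro-$p$ absolute Galois groups. In particular we do not settle the Koszulity conjecture (see Section~\ref{sec:further}).

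The paper is organized as follows. Section~\ref{sec:review} fixes conventions. Section~\ref{sec:SB} introduces the field $F$ and studies cycles on its model. Section~\ref{sec:reciprocity} proves the reciprocity law. The results stated above are proved in Section~\ref{sec:proof}. The last section contains some questions.

\section{Review of Massey products and unipotent representations}
\label{sec:review}
Throughout, $p$ is an odd prime. Let $G$ be a profinite group and let $R$ be a discrete $\F_p$-algebra with trivial action. All cochains are continuous, so they take finitely many values, and $H^2(G,R)=H^2(G,\F_p)\otimes R$. For a $1$-cochain $u$ we put $\partial u(g,h)=u(g)+u(h)-u(gh)$.

Let $\U_n(R)$ be the group of upper triangular unipotent $n\times n$ matrices over $R$. Let $\bar\U_5(R)$ be the quotient of $\U_5(R)$ obtained by forgetting the $(1,5)$-entry. We use W.~Dwyer's description of Massey products (\cite{Dw}; see also \cite[Section 3]{MT1}).

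\begin{defn}
Let $\chi_1,\dots,\chi_4\in H^1(G,\F_p)$. A \emph{defining system} with coefficients in $R$ is a continuous homomorphism $G\to\bar\U_5(R)$ whose entries $u_{ij}$ satisfy $u_{i,i+1}=\chi_i\cdot 1$. The homomorphism property means that
\begin{equation}
\label{eq:system}
\partial u_{ij}=-\sum_{i<k<j}u_{ik}\cup u_{kj},\qquad (i,j)\neq(1,5).
\end{equation}
Its \emph{value} is the class of $u_{12}\cup u_{25}+u_{13}\cup u_{35}+u_{14}\cup u_{45}$ in $H^2(G,R)$. The set of all values is $\langle\chi_1,\dots,\chi_4\rangle_R$, and we omit $R$ when $R=\F_p$. The product is \emph{defined} if it is non-empty, and it \emph{vanishes} if it contains $0$.
\end{defn}

The cochains $(-1)^{j-i-1}u_{ij}$ form a defining system in the sense of \cite[Section 2]{MT1}, with the same value.

All fields below contain a fixed primitive $p$-th root of unity $\zeta$. We write $G_k$ for the absolute Galois group of $k$ and $H^i(k)=H^i(G_k,\F_p)$. For $x\in k^*$ the character $(x)$ is given by $g(\sqrt[p]{x})=\zeta^{(x)(g)}\sqrt[p]{x}$. This identifies $H^1(k)$ with $k^*/k^{*p}$. For $\chi\in H^1(k)$ we let $k_\chi$ be the fixed field of $\ker\chi$. We denote a class and its restrictions by the same letter. The following facts are standard (see \cite{GS}).
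\begin{enumerate}
\item[(a)] The kernel of $H^2(k)\to H^2(k_\chi)$ is $\chi\cup H^1(k)$.
\item[(b)] One has $\chi\cup(x)=0$ if and only if $x$ is a norm from $k_\chi$.
\item[(c)] Let $v$ be a discrete valuation of $k$ whose residue field $k(v)$ has characteristic $\neq p$. There is a linear residue map $\partial_v\colon H^2(k)\to k(v)^*/k(v)^{*p}$, which sends $(x)\cup(y)$ to the class of $y^{v(x)}/x^{v(y)}$.
\item[(d)] Restriction to a finite extension of degree prime to $p$ is injective on $H^i$. The same holds for a union of such extensions.
\end{enumerate}

\section{A product of two Severi--Brauer varieties}
\label{sec:SB}
Let $L$ and $a,b,c$ be as in Theorem~\ref{thm:linear}, and write $b=(B)$, $c=(C)$ with $B,C\in L^*$. Since $a\cup a=0$ and $a\neq 0$, the hypothesis implies that $a,b,c$ are linearly independent. Put $K=L_a$, and let $\sigma$ be the generator of $\Gal(K/L)$ with $a(\sigma)=1$. Then $b$ and $c$ are linearly independent over $K$.

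Following \cite{MTT}, extend $\sigma$ to $K[x_0,\dots,x_{p-1},y_0,\dots,y_{p-1}]$ by
\[
\sigma x_i=x_{i+1},\quad \sigma y_i=y_{i+1}\quad (i<p-1),\qquad \sigma x_{p-1}=Bx_0,\quad \sigma y_{p-1}=Cy_0 .
\]
Then $\sigma^p$ multiplies a form of bidegree $(i,j)$ by $B^iC^j$. Galois descent gives a product $X=X_1\times X_2$ of two Severi--Brauer varieties over $L$, with $X_K=\P^{p-1}_K\times\P^{p-1}_K$. We set $F=L(X)$. The norms from $K(X)$ to $F$ satisfy
\begin{equation}
\label{eq:norms}
N(x_1/x_0)=B,\qquad N(y_1/y_0)=C.
\end{equation}
Hence $a\cup b=a\cup c=0$ over $F$. As $L$ is algebraically closed in $F$, the characters $a,b,c$ remain independent over $F$.

Let $H_1$ and $H_2$ be the divisors $x_0=0$ and $y_0=0$ on $X_K$. The group $\CH^1(X_K)$ is free on $H_1,H_2$, and $\CH^2(X_K)$ is free on $H_1^2,H_1H_2,H_2^2$.

\begin{lem}
\label{lem:cycles}
\begin{enumerate}
\item If a divisor on $X$ has class $iH_1+jH_2$ on $X_K$, then $p$ divides $i$ and $j$.
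\item If a cycle of codimension two on $X$ has class $iH_1^2+mH_1H_2+jH_2^2$ on $X_K$, then $p$ divides $m$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Over $K$ the divisor is cut out by a quotient $\Phi$ of bihomogeneous forms, of bidegree $(i,j)$. Since the divisor is $\sigma$-invariant, $\sigma\Phi=\nu\Phi$ with $\nu\in K^*$. Applying $\sigma$ $p$ times gives $B^iC^j=N_{K/L}(\nu)$. By (b), $a\cup(ib+jc)=0$ over $L$. Hence $p$ divides $i$ and $j$.

(2) Let $\xi$ be the cycle and put $L_1=L(X_1)$. Over $L_1$ the variety $X_1$ has a rational point, so it is a projective space by Ch\^atelet's theorem. Let $\ell$ be a line in it. Intersect $\xi_{L_1}$ with $\ell\times X_2$ and push forward to the second factor. This gives a divisor class of degree $m$ on $(X_2)_{L_1}$, which is the generic fiber of $X\to X_1$. The closure in $X$ of a divisor in this class has $H_2$-coefficient $m$. Now apply (1).
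\end{proof}

The next result is contained in \cite[Propositions 3.2 and 3.3]{MTT}. We give its proof to keep the paper self-contained.

\begin{prop}[Min\'a\v{c}--T\^an--Th\d{o}]
\label{prop:defined}
Let $\kappa$ be a field containing $\zeta$ and let $L=\kappa(z,w)$ be the rational function field in two variables. There are $a,b,c\in H^1(L)$ such that $a\cup b$ and $a\cup c$ are linearly independent and $\langle a,b,c,a\rangle$ is defined over the corresponding field $F$.
\end{prop}
\begin{proof}
Over $k=\kappa(z)$ take $b=(z)$ and $c=(1-z)$. These are independent and $b\cup c=0$. Choose $u$ with $\partial u=-b\cup c$. Then $b,c,u$ are the entries of a homomorphism $G_k\to\U_3(\F_p)$. It is onto, because it is onto modulo the Frattini subgroup. Let $M/k$ be the extension which it cuts out.

For $\epsilon=\pm1$ choose $s_\epsilon\in\Gal(M/k)$ with $b(s_\epsilon)=1$ and $c(s_\epsilon)=\epsilon$. It has order $p$, since $p$ is odd. Let $k(\eta_\epsilon)$ be its fixed field, and let $f_\epsilon\in k[w]$ be the minimal polynomial of $\eta_\epsilon$. The subgroups $\langle s_1\rangle$ and $\langle s_{-1}\rangle$ are not conjugate, so $f_1\neq f_{-1}$. Put $a=(f_1f_{-1})$. The residue of $a\cup(ib+jc)$ at $f_\epsilon$ is the restriction of $ib+jc$ to $k(\eta_\epsilon)$. It is zero only if $i+\epsilon j=0$. Hence $a\cup b$ and $a\cup c$ are independent.

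The group $\langle s_\epsilon\rangle$ meets $\Gal(M/k_b)$ trivially, so $M=k_b(\eta_\epsilon)$. Since $[M:k_b]=p^2=\deg f_\epsilon$, the polynomial $f_\epsilon$ is the norm of $w-\eta_\epsilon$ from $M(w)$ to $L_b$. The restriction of $u$ to $G_{L_b}$ is a character which cuts out a subfield of $M(w)$. By (b) we get $u\cup a=0$ over $L_b$. In the same way $a\cup u=0$ over $L_c$.

Now work over $F$ and put $u_{24}=u$. By \eqref{eq:norms} we can choose $u_{13}$ and $u_{35}$ with $\partial u_{13}=-a\cup b$ and $\partial u_{35}=-c\cup a$. The cocycle $a\cup u+u_{13}\cup c$ restricts to $a\cup u$ over $F_c$. By (a) its class is $\chi\cup c$ for some $\chi\in H^1(F)$. After replacing $u_{13}$ by $u_{13}-\chi$, we can solve \eqref{eq:system} for $u_{14}$. Similarly, after changing $u_{35}$ by a character, the cocycle $b\cup u_{35}+u\cup a$ becomes a coboundary, and we can solve for $u_{25}$.
\end{proof}

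\section{A reciprocity law in codimension two}
\label{sec:reciprocity}
In this section $K$ may be any field containing $\zeta$, and $b=(B)$, $c=(C)$ are any two independent elements of $H^1(K)$. Let $Z$ be a regular integral projective $K$-scheme of dimension $n\geq2$, with function field $E$. Fix line bundles $\mathcal L_1,\dots,\mathcal L_{n-2}$ on $Z$. For a cycle $\xi$ of codimension two put
\[
\deg\xi=\deg_K\bigl(c_1(\mathcal L_1)\cdots c_1(\mathcal L_{n-2})\cap\xi\bigr)\in\Z .
\]
This integer depends only on the rational equivalence class of $\xi$ (see \cite[Chapter 2]{Fu}).

We call an integral closed subscheme $V\subset Z$ \emph{$b$-split} if $B$ is a $p$-th power in $K(V)$, and we define \emph{$c$-split} in the same way.

\begin{lem}
\label{lem:split}
\begin{enumerate}
\item If $V$ is regular and $b$-split, then every integral closed subscheme of $V$ is $b$-split. The same holds for $c$.
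\item Suppose that $V$ is both $b$-split and $c$-split. If $V$ has codimension two, then $p^2$ divides $\deg V$. If $V$ has codimension one, then $p^2$ divides $\deg(V\cdot h)$ for every divisor $h$ on $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
An element of $K(V)$ which is algebraic over $K$ is a regular function on the normalization $\tilde V$ of $V$. This gives (1). In (2) it shows that $\tilde V$ is a scheme over $K(\sqrt[p]{B},\sqrt[p]{C})$, a field of degree $p^2$ over $K$. By the projection formula, each of the two numbers is the degree over $K$ of a zero-cycle on $\tilde V$.
\end{proof}

For $P\in E^*$ we put
\[
h_P=\sum_D\Bigl\lfloor\frac{\ord_DP}{p}\Bigr\rfloor D ,
\]
where $D$ runs over the prime divisors of $Z$.

\begin{prop}
\label{prop:reciprocity}
Let $D_1,\dots,D_s$ be distinct regular prime divisors on $Z$. There is a linear form $\lambda_0\colon H^2(E)\to\F_p$ with the following property. If the divisors of $P,Q\in E^*$ are supported on $\bigcup D_i$ and
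\[
(P)\cup c=0,\qquad b\cup(Q)=0,
\]
then
\[
\lambda_0\bigl((P)\cup(Q)\bigr)=\deg(h_P\cdot h_Q)\bmod p .
\]
\end{prop}
\begin{proof}
Let $I$ be the set of indices $i$ such that $D_i$ is $c$-split and not $b$-split. Let $\partial_i$ be the residue map at $D_i$. We define
\begin{equation}
\label{eq:lambda}
\lambda_0(\alpha)=\sum_{i\in I}\ \sum_{V}\ord_V(\partial_i\alpha)\,\frac{\deg V}{p^2}\ \in\F_p ,
\end{equation}
where $V$ runs over the $b$-split prime divisors of $D_i$. Each such $V$ is also $c$-split, so $\deg V/p^2$ is an integer by Lemma~\ref{lem:split}. The numbers $\ord_V(\partial_i\alpha)$ are well defined modulo $p$, and almost all are zero. Thus $\lambda_0$ is a linear form.

Let $P$ and $Q$ be as in the statement, and put $M_i=\ord_{D_i}P$, $N_i=\ord_{D_i}Q$. Let $m_i,n_i\in\{0,\dots,p-1\}$ be their residues modulo $p$. With $D_P=\sum m_iD_i$ and $D_Q=\sum n_iD_i$ we have the linear equivalences
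\begin{equation}
\label{eq:equiv}
D_P\sim-p\,h_P,\qquad D_Q\sim-p\,h_Q .
\end{equation}
Taking residues of $(P)\cup c$ and $b\cup(Q)$, we see that $D_i$ is $c$-split if $m_i\neq0$, and $b$-split if $n_i\neq0$. So we can write
\[
D_P=D'+D'',\qquad D'=\sum_{i\in I}m_iD_i ,
\]
where every component of $D''$ is both $b$-split and $c$-split.

Let $i\in I$. Then $n_i=0$, so $D_i$ is not a component of $D_Q$. Let $V$ be a prime divisor of $D_i$, and let $\pi_j$ be a local equation of $D_j$ at the generic point of $V$. By (c),
\[
\ord_V\partial_i\bigl((P)\cup(Q)\bigr)\equiv\sum_{j\neq i}(M_iN_j-N_iM_j)\ord_V(\pi_j|_{D_i})\equiv m_i\sum_{j\neq i}n_j\ord_V(\pi_j|_{D_i})\pmod p .
\]
The last sum is the multiplicity of $V$ in the cycle $D_i\cdot D_Q$. Every component of this cycle lies on a component of $D_Q$, so it is $b$-split by Lemma~\ref{lem:split}(1). Hence all of these components are counted in \eqref{eq:lambda}, and
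\begin{equation}
\label{eq:first}
\lambda_0\bigl((P)\cup(Q)\bigr)=\frac{\deg(D'\cdot D_Q)}{p^2}\bmod p .
\end{equation}

By \eqref{eq:equiv} and Lemma~\ref{lem:split}(2),
\[
\deg(D''\cdot D_Q)=-p\deg(D''\cdot h_Q)\equiv0\pmod{p^3}.
\]
Therefore
\[
\deg(D'\cdot D_Q)\equiv\deg(D_P\cdot D_Q)=p^2\deg(h_P\cdot h_Q)\pmod{p^3}.
\]
Together with \eqref{eq:first}, this proves the proposition.
\end{proof}

\begin{rmk}
The regularity of the $D_i$ is used in Lemma~\ref{lem:split}(1). A singular $b$-split divisor can contain points which are not $b$-split, for instance where conjugate branches meet. For this reason we shall choose the model $Z$ after the defining systems, and then pass to a limit.
\end{rmk}

\section{Fields without the fourfold vanishing property}
\label{sec:proof}
We return to $L$, $K$, $\sigma$, $X$ and $F$ as in Section~\ref{sec:SB}. If $F'/F$ is finite of degree prime to $p$, then $a,b,c$ are independent over $F'$ by (d). In particular $E=F'\otimes_LK$ is the field $F'_a$, and $\sigma$ generates $\Gal(E/F')$.

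\begin{lem}[{cf.\ \cite[Lemma 4.1]{MTT}}]
\label{lem:norm}
Let $F'$ and $E$ be as above. Let $u\colon G_{F'}\to\F_p$ be a cochain whose restriction to $G_E$ is the character $(P)$, where $P\in E^*$.
\begin{enumerate}
\item If $\partial u=-a\cup b$, then $\sigma P/P=B^{-1}t^p$ for some $t\in E^*$ with $N_{E/F'}(t)=B$.
\item If $\partial u=-c\cup a$, then $\sigma P/P=Ct^p$ for some $t\in E^*$ with $N_{E/F'}(t)=C^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $u(gh)=u(g)+u(h)+a(g)b(h)$. Choose $s\in G_{F'}$ with $a(s)=1$ and $b(s)=0$. Then $u(s^p)=0$. Comparing the values of $u$ on $hs=s(s^{-1}hs)$ gives $u(s^{-1}hs)=u(h)-b(h)$ for $h\in G_E$. Choose $p$-th roots $\theta$ of $P$ and $\beta$ of $B$, and put $t=\beta\,s(\theta)/\theta$. For $h\in G_E$,
\[
h(t)/t=\zeta^{\,b(h)+u(s^{-1}hs)-u(h)}=1 .
\]
So $t\in E$, and $t^p=B\,\sigma P/P$. Since $s$ fixes $\beta$,
\[
N_{E/F'}(t)=\prod_{i=0}^{p-1}s^i(t)=B\,s^p(\theta)/\theta=B\zeta^{u(s^p)}=B .
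\]

(2) The cochain $u'(g)=a(g)c(g)-u(g)$ satisfies $\partial u'=-a\cup c$ and restricts to $(P^{-1})$ on $G_E$. Apply (1) with $c$ in place of $b$, and invert $t$.
\end{proof}

Let $Y$ be a regular integral projective $L$-scheme, and let $f\colon Y\to X$ be a surjective, generically finite $L$-morphism of degree $d$ prime to $p$. Put $F'=L(Y)$. Then $Z=Y\times_LK$ is regular and integral, with function field $E=F'_a$, and $Z\to Y$ is an \'etale Galois cover with group $\langle\sigma\rangle$. We also write $f$ for $Z\to X_K$. We have $\dim Z=2p-2$. To define $\deg$ as in Section~\ref{sec:reciprocity}, we take $p-2$ copies of the line bundle of $f^*H_1$ and $p-2$ copies of that of $f^*H_2$. By the projection formula,
\begin{equation}
\label{eq:deg}
\deg\xi=\text{the coefficient of $H_1H_2$ in $f_*\xi$}.
\end{equation}

We say that a divisor $h$ on $Z$ has \emph{type} $(i,j)\in\Z^2$ if
\[
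\sigma h-h=\dv t\quad\text{for some $t\in E^*$ with $N_{E/F'}(t)=B^iC^j$}.
\]
Types add when divisors are added. By \eqref{eq:norms}, $f^*H_1$ has type $(1,0)$ and $f^*H_2$ has type $(0,1)$.

\begin{lem}
\label{lem:degree}
If $h$ has type $(i,j)$ and $h'$ has type $(i',j')$, then
\[
\deg(h\cdot h')\equiv d\,(ij'+ji')\pmod p .
\]
\end{lem}
\begin{proof}
The divisor $h_0=h-f^*(iH_1+jH_2)$ has type $(0,0)$. By Hilbert's Theorem 90, $\sigma h_0-h_0=\dv(\sigma g/g)$ for some $g\in E^*$. Then $h_0-\dv g$ is $\sigma$-invariant, so it is the pull-back $\Delta_K$ of a divisor $\Delta$ on $Y$. We treat $h'$ in the same way and obtain
\[
h\sim f^*H+\Delta_K,\qquad h'\sim f^*H'+\Delta'_K ,
\]
where $H=iH_1+jH_2$ and $H'=i'H_1+j'H_2$. By the projection formula and flat base change,
\[
f_*(h\cdot h')=d\,H\cdot H'+H\cdot(f_*\Delta')_K+H'\cdot(f_*\Delta)_K+\bigl(f_*(\Delta\cdot\Delta')\bigr)_K .
\]
The coefficient of $H_1H_2$ in the first term is $d(ij'+ji')$. In the next two terms it is divisible by $p$ by Lemma~\ref{lem:cycles}(1), and in the last term by Lemma~\ref{lem:cycles}(2). We conclude by \eqref{eq:deg}.
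\end{proof}

Suitable schemes $Y$ are provided by O.~Gabber's refinement of de Jong's theorem on alterations. We need only the following part of it. In characteristic zero, Hironaka's theorem suffices.

\begin{thm}[{Gabber, \cite[Theorem 2.1]{IT}}]
\label{thm:Gabber}
Let $L$ be a field of characteristic $\neq p$, let $X'$ be an integral projective $L$-scheme, and let $T\subsetneq X'$ be a closed subset. There are a regular integral projective $L$-scheme $Y$ and a surjective, generically finite $L$-morphism $Y\to X'$ of degree prime to $p$, such that the preimage of $T$ is the support of a strict normal crossings divisor.
\end{thm}

\begin{prop}
\label{prop:finite}
Let $F'/F$ be finite of degree prime to $p$. Suppose that finitely many defining systems for $\langle a,b,c,a\rangle$ over $F'$ are given, each with coefficients in some $\F_p$-algebra. Then there is a linear form $\lambda$ on $H^2(F')$ such that $\lambda\otimes\id$ sends the value of each system to $1$.
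\end{prop}
\begin{proof}
Put $E=F'_a$. Consider one of the systems $(u_{ij})$, with coefficients in $R$ and value $\alpha$. We may assume that $R\neq0$. Choose an $\F_p$-basis $(e_k)$ of $R$ with $e_0=1$, and write
\[
u_{13}=\sum_k u^{(k)}e_k,\qquad u_{35}=\sum_k v^{(k)}e_k .
\]
These sums are finite. By \eqref{eq:system} we have $\partial u^{(0)}=-a\cup b$ and $\partial v^{(0)}=-c\cup a$, while $u^{(k)}$ and $v^{(k)}$ are characters of $G_{F'}$ for $k\neq0$. So all of these cochains restrict to characters of $G_E$. We write these restrictions as $(P_k)$ and $(Q_k)$, where $P_0,Q_0\in E^*$ and $P_k,Q_k\in F'^*$ for $k\neq0$.

The cochain $a$ is zero on $G_E$. Hence the equations \eqref{eq:system} for $u_{14}$ and $u_{25}$ give
\begin{equation}
\label{eq:orth}
(P_k)\cup c=0,\qquad b\cup(Q_k)=0\qquad\text{in $H^2(E)$, for all $k$},
\end{equation}
and the value of the system satisfies
\begin{equation}
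\label{eq:value}
\res_{E}(\alpha)=\sum_{k,l}\bigl((P_k)\cup(Q_l)\bigr)\otimes e_ke_l .
\end{equation}

Doing this for all the given systems, we obtain finitely many elements of $E^*$. Let $X'$ be the normalization of $X$ in $F'$. Choose a closed subset $T\subsetneq X'$ such that all these elements are units on $(X'\setminus T)\times_LK$. Let $Y$ be as in Theorem~\ref{thm:Gabber}. It is enough to find $\lambda$ over $L(Y)$, since we can then compose it with restriction. So we may assume that $F'=L(Y)$, and we use the notation introduced before Lemma~\ref{lem:degree}. Since $Z\to Y$ is \'etale, the components $D_1,\dots,D_s$ of the preimage of $T$ in $Z$ are regular. Let $\lambda_0$ be the form attached to them by Proposition~\ref{prop:reciprocity}. It is the same for all the given systems.

By Lemma~\ref{lem:norm}(1), $\sigma(\dv P_0)=\dv P_0+p\dv t$ with $N_{E/F'}(t)=B$. Dividing the coefficients by $p$ and taking integer parts, we get $\sigma h_{P_0}=h_{P_0}+\dv t$. Thus $h_{P_0}$ has type $(1,0)$. Similarly, $h_{Q_0}$ has type $(0,-1)$ by Lemma~\ref{lem:norm}(2). For $k\neq0$ the divisors $h_{P_k}$ and $h_{Q_k}$ are $\sigma$-invariant, so they have type $(0,0)$. By \eqref{eq:orth}, Proposition~\ref{prop:reciprocity} and Lemma~\ref{lem:degree},
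\[
\lambda_0\bigl((P_k)\cup(Q_l)\bigr)=
\begin{cases}
-d&\text{if $k=l=0$},\\
0&\text{otherwise}.
\end{cases}
\]
Now \eqref{eq:value} shows that $(\lambda_0\otimes\id)(\res_E\alpha)=-d\cdot1$. As $d$ is prime to $p$, we can take $\lambda=-d^{-1}\lambda_0\circ\res_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The space of linear forms on $H^2(\Omega)$ is compact for the topology of pointwise convergence. Each defining system over $\Omega$, with value $\alpha$, determines the closed subset of those $\lambda$ for which $(\lambda\otimes\id)(\alpha)=1$. So it is enough to show that finitely many of these subsets have a common point.

The group $G_\Omega$ is the intersection of the groups $G_{F'}$, where $F'$ runs over the finite subextensions of $\Omega/F$. A continuous homomorphism from $G_\Omega$ to a finite group extends to one of these groups, and two extensions agree on a smaller one. Hence finitely many defining systems over $\Omega$ are restrictions of defining systems for $\langle a,b,c,a\rangle$ over a single $F'$. Proposition~\ref{prop:finite} gives a suitable form on $H^2(F')$. By (d), $H^2(F')$ is a subspace of $H^2(\Omega)$, and any extension of the form to $H^2(\Omega)$ is a common point.
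\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L$, $a,b,c$ and $F$ as in Proposition~\ref{prop:defined}. Let $\Omega$ be the fixed field of a Sylow pro-$p$-subgroup of $G_F$. Then $G_\Omega$ is a pro-$p$-group, and every finite subextension of $\Omega/F$ has degree prime to $p$. The product $\langle a,b,c,a\rangle$ is defined over $F$, hence over $\Omega$. By Theorem~\ref{thm:linear} it does not contain $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:relation}]
Let $G=G_\Omega$ with $\Omega$ as in the previous proof, and let $\lambda$ be given by Theorem~\ref{thm:linear}. For a minimal presentation $G=S/N$, the group $H^1(N,\F_p)^G$ is the Pontryagin dual of the compact group $N/N^p[N,S]$. So the linear form $\lambda\circ\trg$ is evaluation at some $r\in N$. This means that $\lambda=\tr_r$.
\end{proof}

\section{Further directions}
\label{sec:further}
The equations of a defining system are not linear, but the obstruction found here is. We do not know whether this is a general feature of length four.

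\begin{question}
Let $G$ be a pro-$p$ absolute Galois group. Suppose that $0$ lies in the affine span of a fourfold Massey product of characters of $G$. Does the product contain $0$?
\end{question}

The proof uses that the classes of $h_{P_0}$ and $h_{Q_0}$ are determined by $a\cup b$ and $c\cup a$, up to divisors defined over $L$. We have no such control of the entries which lie further from the diagonal in a longer defining system. This is why the argument is confined to length four.

Finally, Theorem~\ref{thm:main} does not contradict L.~Positselski's conjecture that $H^*(k,\F_p)$ is a Koszul algebra when $\zeta\in k$. That conjecture implies the vanishing of a different family of operations, the tensor Massey products, whose indeterminacy is larger (see \cite{Po}). For finitely generated maximal pro-$p$ Galois groups it follows from \cite{Ps}. In general it remains open, and it is the natural candidate for a restriction on relations of all lengths in pro-$p$ absolute Galois groups.

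\begin{thebibliography}{MTT}
\bibitem[Dw]{Dw} W. G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975), 177--190.
\bibitem[EM]{EM} I. Efrat and E. Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. 19 (2017).
\bibitem[Fl]{Fl} M. Florence, \emph{Z\'ero-cycles de degr\'e un sur les espaces homog\`enes}, Int. Math. Res. Not. (2004).
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Studies in Advanced Mathematics 101, Cambridge University Press, 2006.
\bibitem[HaW]{HaW} Y. Harpaz and O. Wittenberg, \emph{The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023).
\bibitem[HW]{HW} M. J. Hopkins and K. G. Wickelgren, \emph{Splitting varieties for triple Massey products}, J. Pure Appl. Algebra 219 (2015).
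\bibitem[IT]{IT} L. Illusie and M. Temkin, \emph{Gabber's modification theorem (log smooth case)}, Expos\'e X in: Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque 363--364 (2014).
\bibitem[Ma]{Ma} E. Matzri, \emph{Triple Massey products in Galois cohomology}, arXiv:1411.4146.
\bibitem[MS1]{MS1} A. Merkurjev and F. Scavia, \emph{The Massey vanishing conjecture for fourfold Massey products modulo 2}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).
\bibitem[MS2]{MS2} A. Merkurjev and F. Scavia, \emph{Degenerate fourfold Massey products over arbitrary fields}, J. Eur. Math. Soc. (2026).
\bibitem[MT1]{MT1} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc. 19 (2017), 255--284; arXiv:1307.6624.
\bibitem[MT2]{MT2} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products vanish over all fields}, J. London Math. Soc. 94 (2016).
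\bibitem[MTT]{MTT} J. Min\'a\v{c}, N. D. T\^an and N. X. Th\d{o}, \emph{Counterexamples to the Massey Vanishing Conjecture for odd primes}, arXiv:2612.45703.
\bibitem[Po]{Po} L. Positselski, \emph{Koszulity of cohomology $=$ $K(\pi,1)$-ness $+$ quasi-formality}, J. Algebra 483 (2017); arXiv:1507.04691.
\bibitem[Ps]{Ps} P. Pstr\k{a}gowski, \emph{The Elementary Type Conjecture is true}, arXiv:2612.34634.
\bibitem[Qu]{Qu} C. Quadrelli, \emph{Massey products in Galois cohomology and the Elementary Type Conjecture}, J. Number Theory 258 (2024).
\end{thebibliography}

\end{document}
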